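\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{alg}[thm]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\defi}[1]{\textbf{#1}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
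\DeclareMathOperator{\dv}{div}

\title[A sharp intersection inequality for $X_1(p)$]{A Sharp Intersection Inequality for $X_1(p)$ from Its Bad Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two distinct maps of degrees $m_1,m_2$ from a complex curve to the modular curve $X_1(p)$ agree in at most $(p-1)(m_1+m_2)/4$ points. This is attained for every prime $p\equiv 1 \bmod 4$. The proof takes place in the bad fibre at $p$, and it extends to sums of Hecke correspondences. We deduce a sharp inequality for N\'eron--Tate heights, and we show that Chabauty's method determines the points of degree $d$ on $X_1(p)$ whenever $d\leq cp/\log p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The study of rational points on a curve $X$ of genus $g$ often leads to the intersection theory of $X\times X$. Let $\Delta$ be the diagonal, let $F$ be the sum of a horizontal and a vertical fibre, and put
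\[\tau(X)=\min\{t\in\mathbb{R} \mid tF-\Delta \text{ is nef}\}.\]
This number bounds how often two maps from another curve to $X$ can agree. It also governs height inequalities of the kind introduced by Mumford \cite{Mum65} and Vojta \cite{Voj89}. One always has $1+\sqrt{g}\leq\tau(X)\leq 1+g$. The lower bound comes from the self-intersection and the upper bound from the theta divisor.

On the other hand, $\tau(X)$ is hard to compute for a given curve. Kouvidakis \cite{Kou93} obtained upper bounds from pencils of small degree. Ciliberto--Kouvidakis \cite{CK99} and Ross \cite{Ros07} treated very general curves by degeneration. Modular curves are not general, and their gonality is linear in the genus \cite{Abr96}. For such curves one can use the volume estimates of Hwang--To \cite{HT02}, as Bakker and Tsimerman did in their work on the geometric Frey--Mazur conjecture \cite{BT16}. Those estimates are limited by the injectivity radius. As far as we know, even the order of magnitude of $\tau(X_1(p))$ is not in the literature.

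Let $p\geq5$ be a prime and $X=X_1(p)$, so that $g=(p-5)(p-7)/24$. Our main result is the following.

\begin{thm}\label{thmA}
The divisor $\frac{p-1}{4}F-\Delta$ is nef on $X\times X$. If $p\equiv1\bmod 4$, then $\tau(X)=\frac{p-1}{4}$.
\end{thm}

For the other primes, the theorem determines $\tau(X)$ up to a factor of $\sqrt{3/2}+o(1)$. The same method treats many Hecke correspondences $T_n$ at once.

\begin{thm}\label{thmB}
If $m\geq 1$ and $8m+1<p$, then the divisor
\[\frac{m^2(p-1)}{3}\,F-\sum_{n=1}^m(m+1-n)\,T_n\]
is nef on $X\times X$.
\end{thm}

Applying Theorem~\ref{thmA} to each $T_n$ separately would give a coefficient of order $m^3p$. The saving of a factor $m$ is what we need for Chabauty's method. Both theorems are proved in three steps:
\begin{enumerate}
\item We test nefness on the special fibre of a regular model at $p$. A twist by vertical divisors moves the problem to a blow-up of the square of an Igusa curve (Section~\ref{reduction}).
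\item On the Igusa curve, a point of order $p$ becomes an invariant differential, so the Weierstrass coefficients become functions. Their poles lie at the supersingular points. The number of these has order $p$, whereas the genus has order $p^2$.
\item We cut out the diagonal by equating Weierstrass coefficients, and the $T_n$ by Hankel determinants in these coefficients (Section~\ref{isogenies}).
\end{enumerate}
The idea of bounding $\tau$ by degeneration is that of \cite{CK99,Ros07}. The model in Step~(1) is that of Gross and Schoen \cite{GS95}. The power series behind Step~(3) comes from the isogeny algorithms of Elkies \cite{Elk98} and Bostan--Morain--Salvy--Schost \cite{BMSS08}.

\subsection{Applications} We describe three consequences.

\subsubsection*{Elliptic surfaces} The $j$-map on $X$ has degree $(p^2-1)/2$. Theorem~\ref{thmA} therefore gives the following at once.

\begin{cor}\label{corsurf}
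Let $B$ be a smooth projective complex curve. Let $E_1,E_2$ be elliptic curves over $\C(B)$, each with a point of order $p$, whose classifying maps $x_1,x_2\colon B\to X$ are distinct. Then
\[\#\{b\in B\mid x_1(b)=x_2(b)\}\leq\frac{\deg j(E_1)+\deg j(E_2)}{2(p+1)}.\]
\end{cor}

The bound does not depend on the genus of $B$.

\subsubsection*{N\'eron--Tate heights} Embed $X$ in its Jacobian $J$ using a rational cusp $c_0$. Write $\langle\cdot,\cdot\rangle$ for the N\'eron--Tate pairing and $|\cdot|$ for its norm.

\begin{cor}\label{corheight}
Let $p\geq 11$ and $\varepsilon>0$. For all $x,y\in X(\overline{\Q})$,
\[\langle x,y\rangle\geq-\Big(\frac{3}{p-7}+\varepsilon\Big)\big(|x|^2+|y|^2\big)-O_{p,\varepsilon}(1).\]
The constant $3/(p-7)$ is best possible if $p\equiv1\bmod4$.
\end{cor}

Mumford's inequality bounds the pairing from above when $x\neq y$. Together, the two show that distinct points of large and comparable height are orthogonal up to a cosine of size $O(1/p)$.

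\subsubsection*{Symmetric Chabauty} Let $J_e$ be the \defi{winding quotient} of $J$, whose differentials are spanned by the newforms $f$ with $L(f,1)\neq0$. The group $J_e(\Q)$ is finite by Kato \cite[Corollary~14.3]{Kat04}. Consider the map
\[\alpha_d\colon X^{(d)}\to J_e,\qquad D\mapsto[D-dc_0]\]
on the $d$th symmetric power. The work of Mazur \cite{Maz78}, Kamienny \cite{Kam92} and Merel \cite{Mer96} on torsion rests on the behaviour of such maps at cuspidal divisors; see also \cite{Van00,DKSS23}. To apply Chabauty's method to all of $X^{(d)}$, in the sense of Siksek \cite{Sik09}, one must rule out contracted curves.

\begin{thm}\label{thmC}
There is an effective absolute constant $c>0$ such that $\alpha_d$ is a finite morphism for $d\leq cp/\log p$. In this range, for every prime $\ell$, including $\ell=p$, the Vologodsky integrals of the differentials of $J_e$ have finitely many common zeros in $X^{(d)}(\Q_\ell)$. These zeros include $X^{(d)}(\Q)$.
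\end{thm}

The range is optimal up to the logarithm, because $\alpha_{p-1}$ contracts a curve (Example~\ref{excontract}). Finiteness of $X^{(d)}(\Q)$ is known in a larger range from Faltings' theorem \cite{Fre94,Abr96}, but that argument is ineffective. Ours gives an algorithm.

\begin{cor}\label{coralg}
There are an absolute constant $C$ and an algorithm with the following property. Given $d$, it lists the finitely many $j$-invariants of elliptic curves that have a point of prime order $p>Cd\log 2d$ over a number field of degree at most $d$.
\end{cor}

One expects this list to be empty, since torsion primes in degree $d$ should be $O(d)$. We fall short of proving this. Our argument excludes curves in the fibres of $\alpha_d$, but it does not exclude isolated non-cuspidal points.

\subsection{Why Reduce at $p$?} Kaya \cite{Kay22} argues that primes of bad reduction can give global information that convenient good primes do not. Yap's recent proof of Merel's theorem \cite{Yap26}, which integrates on $X_0(p)$ at $p$ itself, is one instance.

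Theorem~\ref{thmA} is another, because it is false modulo small good primes $\ell$. The square of Frobenius acts as the diamond operator $\langle\ell\rangle$ on the $(\ell-1)(p^2-1)/24$ supersingular points of $X$ modulo $\ell$. So two maps of degrees $\ell^2$ and $1$ agree in that many points. This violates the theorem as soon as $(\ell-1)(p+1)>6(\ell^2+1)$.

\subsection{Outline} Section~\ref{prelim} fixes notation. In Section~\ref{reduction} we prove a nefness criterion in characteristic $p$ and deduce Theorem~\ref{thmA}. Section~\ref{isogenies} proves Theorem~\ref{thmB}, and Section~\ref{winding} proves Theorem~\ref{thmC}. The algorithm is in Section~\ref{algorithm}. The examples in Section~\ref{examples} establish the sharpness claims.

\section{Preliminaries}\label{prelim}

Throughout, $p\geq5$ is prime and $X=X_1(p)$. Its non-cuspidal points are pairs $(E,P)$ with $P$ of order $p$. We put $\mu=\deg j=(p^2-1)/2$. Implied constants without subscripts are absolute and effective.

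\subsection{Correspondences} Let $F_1,F_2$ be fibres of the two projections of $X\times X$, so that $F=F_1+F_2$. We write $\equiv$ for numerical equivalence. A divisor $Z$ acts on $H^1(X,\C)$ by $Z^*=\pr_{1*}\pr_2^*$, and its transpose ${}^tZ$ acts by the adjoint. The Lefschetz formula reads
\begin{equation}\label{lefschetz}
\Gamma\cdot Z=(\Gamma\cdot F_1)(Z\cdot F_2)+(\Gamma\cdot F_2)(Z\cdot F_1)-\Tr\big(({}^t\Gamma)^*Z^*\big).
\end{equation}

\subsection{Hecke Correspondences} For $n\geq1$ and $k\in\F_p^\times$, consider the pairs $((E_1,P_1),(E_2,P_2))$ admitting an isogeny $\phi\colon E_1\to E_2$ of degree $n$ with $\phi(P_1)=kP_2$.\footnote{The isogeny need not be cyclic.} Let $T_{n,k}$ be the closure of this locus, as a reduced divisor. Put $T_n=T_{n,1}$, so that $T_1=\Delta$.

Between curves without complex multiplication, an isogeny of given degree is unique up to sign. Hence $T_n$ is the usual Hecke correspondence. For the same reason, $T_{n,k}$ and $T_{n,k'}$ have no common component unless $k'=\pm k$.

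The newforms $f=\sum a_nq^n$ of weight $2$ and level $p$ form an orthogonal basis of $H^0(X,\Omega^1)$. If $f$ has character $\chi$, then
\begin{equation}\label{eigen}
T_{n,k}^*f=\overline{\chi(k)}\,a_nf,\qquad({}^tT_{n,k})^*f=\chi(k)\,\overline{a_n}\,f.
\end{equation}

We will need a crude bound that is valid for all $n$. Let $\sigma(n)$ be the sum of the divisors of $n$.

\begin{lem}\label{crude}
Let $Z$ be $T_n$, or a combination with coefficients in $[0,1]$ of the components of $\bigcup_kT_{pn,k}$. Then $p^2\sigma(n)F-Z$ is nef.
\end{lem}

\begin{proof}
Let $M_n\subset\PP^1\times\PP^1$ be the curve of pairs of $j$-invariants related by an isogeny of degree $n$. It has bidegree $(\sigma(n),\sigma(n))$. In the first case, $Z\leq(j\times j)^*M_n$.

In the second case, put $j'(E,P)=j(E/\langle P\rangle)$. If $\phi$ has degree $pn$ and $\phi(P_1)=kP_2$, then the composite $E_1\to E_2/\langle P_2\rangle$ kills $E_1[p]$. It is therefore $p$ times an isogeny of degree $n$, and $Z\leq(j\times j')^*M_n$.

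In both cases $0\leq Z\leq Z'$, where $Z'$ is reduced and $Z'\equiv\sigma(n)\mu F$. For an irreducible curve $C$, adjunction gives $C^2\geq-2g\,C\cdot F$. Hence
\[C\cdot Z\leq C\cdot Z'-\min(0,C^2)\leq(\sigma(n)\mu+2g)\,C\cdot F\leq p^2\sigma(n)\,C\cdot F.\qedhere\]
\end{proof}

\section{Reduction at $p$}\label{reduction}

In this section we turn equations in characteristic $p$ into nef divisors in characteristic zero.

\subsection{Igusa Curves} Fix $N\geq5$ prime to $p$ and put $Y=X_1(Np)$.\footnote{The auxiliary level only serves to remove automorphisms.} Let $\zeta$ be a primitive $p$th root of unity, and let $R=W(\overline{\F}_p)[\zeta]$, with uniformizer $\pi$.

Let $\cY$ be the balanced model of $Y$ over $R$. Its non-cuspidal part $\cY^\circ$ classifies elliptic curves $E$ with a point of order $N$ and a triple $(G,P,P')$. Here $G\subset E$ is a finite flat subgroup of order $p$, and $P,P'$ are Drinfeld generators of $G$ and of its Cartier dual with $P'(P)=\zeta$. We use the following facts from \cite[Chapters~12, 13]{KM85} and \cite[Sections~5--8]{Gro90}.
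\begin{itemize}
\item The scheme $\cY$ is regular, and it is flat and projective over $R$. Its special fibre consists of two smooth connected curves $I,I'$ of multiplicity one. They cross transversally at the set $\Sigma$ of supersingular points. The Atkin--Lehner automorphism $w$ at $p$ exchanges them.
\item On $I$, the group $G$ is the kernel of Frobenius. The map $I\to X_1(N)_{\overline{\F}_p}$ has degree $p-1$. It is totally ramified at $\Sigma$ and \'etale elsewhere.
\item Pulling back the invariant differential of $\mathbb{G}_m$ by $P'\colon G\to\mathbb{G}_m$ gives a section $a$ of the Hodge bundle on $I$. Its divisor on the complete curve $I$ is $\Sigma$.
\end{itemize}

Let $\mu_N$ be the degree of $j$ on $X_1(N)$. The Hodge bundle has degree $\mu_N/12$ there, and $Y\to X$ has degree $2\mu_N$. Therefore
\begin{equation}\label{count}
s:=\#\Sigma=\frac{(p-1)\mu_N}{12}=\frac{p-1}{24}\deg(Y\to X).
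\end{equation}

Let $U\subset I$ be the complement of $\Sigma$ and the cusps. Over $U$ there is a unique equation
\[E\colon y^2=x^3+Ax+B\quad\text{with}\quad a=dx/2y.\]
The functions $A$ and $B$ are constant multiples of $E_4/a^4$ and $E_6/a^6$. They are regular outside $\Sigma$, and their poles have order at most $4$ and $6$. On $I\times I$ we obtain four functions $A_1,B_1,A_2,B_2$, which we give the \defi{weights} $4,6,4,6$.

An isogeny between curves in Weierstrass form is \defi{normalized} if it pulls $dx/2y$ back to $dx/2y$. Over $U$, an isogeny of degree prime to $p$ carries one triple $(G,P,P')$ to another if and only if it is normalized. Indeed, $P=0$ there, and a character of $\mu_p$ is determined by its differential.

\subsection{A Model of the Square} Let $\cW$ be the blow-up of $\cY\times_R\cY$ along $I\times I$. It differs from the product only above $\Sigma\times\Sigma$. At such a point the product has formal equations $u_1v_1=u_2v_2=\pi$, where $v_i=0$ defines $I$. One of the two charts of $\cW$ is
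\[v_1=\lambda v_2,\qquad u_2=\lambda u_1,\qquad\pi=\lambda u_1v_2,\]
and the other is symmetric. So $\cW$ is regular, and it is also the blow-up along $I'\times I'$. Its special fibre is $S+S'+V+V'$, where
\begin{itemize}
\item $S$ and $S'$ are the blow-ups of $I\times I$ and $I'\times I'$ at $\Sigma\times\Sigma$;
\item $V\cong I\times I'$ and $V'\cong I'\times I$. Near an exceptional curve, they are given by $\lambda=0$ and $\lambda=\infty$.
\end{itemize}
The surface $S$ meets $S'$ in the sum $\cE$ of the exceptional curves. It meets $V$ and $V'$ in the strict transforms of $I\times\Sigma$ and $\Sigma\times I$. Write $\Sigma_i$ for the pullback of $\Sigma$ to $S$ by $\pr_i$. The reduced boundary of $S$ is then
\[M:=(S'+V+V')|_S=\Sigma_1+\Sigma_2-\cE.\]

For $p\nmid n$, let $\cT_n$ be the closure in $\cW$ of the pullback of $T_n$ to $Y\times Y$. Let $Z_n\subset S$ be the reduced closure of the locus in $U\times U$ where there is a normalized isogeny $E_1\to E_2$ of degree $n$.

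\begin{lem}\label{heckeclosure}
The divisor $\cT_n$ is disjoint from $V$ and $V'$, and $\cT_n|_S=Z_n$. Every component of $Z_n$ is dominant and generically \'etale over both factors.
\end{lem}

\begin{proof}
Let $\cH$ classify two points of $\cY^\circ$ together with an isogeny of degree $n$ carrying the first triple $(G,P,P')$ to the second. No condition is imposed at level $N$. Since $nN$ is invertible in $R$, both projections $\cH\to\cY^\circ$ are finite \'etale.

The two pullbacks of $I$ to $\cH$ are reduced and have the same support, so they are equal. Hence $\cH$ maps to $\cW$. Moreover, $v_1/v_2$ is a unit on $\cH$ at the supersingular points, and the image avoids $V$ and $V'$.

A curve with transcendental $j$-invariant has endomorphism ring $\Z$, in every characteristic. So at the generic points of $\cH$ and of its special fibre, the isogeny is determined up to sign by the two curves. The level structure fixes the sign. Since $\cH\to\cW$ is unramified, it is birational onto $\cT_n$, and it maps the reduced curve $\pr_1^*I$ birationally onto $Z_n$. This curve is the pullback of $S$. The projection formula now proves the lemma away from the cusps.

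Both projections of $\cH$ are finite, so any remaining point of $\cT_n$ has two cuspidal coordinates. The special fibre has finitely many such points. The intersection of $\cT_n$ with a component of that fibre has pure dimension one, so these points contribute nothing further.
\end{proof}

\subsection{The Criterion} We regard polynomials in $A_1,B_1,A_2,B_2$ as rational functions on $S$.

\begin{prop}\label{criterion}
Let $c_1,\dots,c_m\geq0$ with $m<p$, and put $Z=\sum c_nZ_n$. Let $\cF$ be a finite set of weighted homogeneous polynomials of weight at most $W$. Assume the following.
\begin{enumerate}
\item For every irreducible curve $C\subset S$ meeting $U\times U$, the multiplicity of $C$ in $Z$ equals $\min_{\Phi\in\cF}\ord_C\Phi$.
\item For any two elliptic curves over $\overline{\F}_p$, with coefficients $(A,B)$ and $(A',B')$, there are $\Phi\in\cF$ and $\lambda\neq 0$ with $\Phi(A,B,\lambda^4A',\lambda^6B')\neq0$.
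\end{enumerate}
Then $\frac{W(p-1)}{24}F-\sum c_nT_n$ is nef on $X\times X$.
\end{prop}

\begin{proof}
We first show that $WM-Z$ is nef on $S$. A monomial of weight $k$ is regular outside $M$. It has a pole of order at most $k$ along every component of $M$, including the exceptional ones. So if $\Phi\in\cF$ has weight $k$ and is nonzero on $S$, condition (1) shows that
\[D_\Phi=\dv\Phi+kM-Z\]
is effective. We have $WM-Z\equiv D_\Phi+(W-k)M$. An irreducible curve $C\subset S$ is of one of four types.
\begin{itemize}
\item \emph{The curve $C$ meets $U\times U$.} By (1), some $D_\Phi$ does not contain $C$. Neither does $M$. Hence $(WM-Z)\cdot C\geq0$.
\item \emph{The curve $C$ is a fibre above a cusp.} It is numerically equivalent to a general fibre, which is of the first type.
\item \emph{The curve $C$ is the strict transform of a fibre above $\Sigma$.} Then $M\cdot C=s-s=0$. Also $Z\cdot C=0$ by Lemma~\ref{heckeclosure}, because $C\subset V\cup V'$.
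\item \emph{The curve $C$ is exceptional.} Locally, $a/u_i$ generates the Hodge bundle. Thus $\tilde A_i=u_i^4A_i$ and $\tilde B_i=u_i^6B_i$ are regular, and their values at $u_i=0$ are the coefficients of an elliptic curve. We have
\[u_1^k\Phi=\Phi(\tilde A_1,\tilde B_1,\lambda^{-4}\tilde A_2,\lambda^{-6}\tilde B_2),\]
and $\lambda$ is a coordinate on $C$. By (2), some $D_\Phi$ does not contain $C$. Since $M\cdot C=1$, we get $(WM-Z)\cdot C\geq0$.
\end{itemize}

Next, choose sections of $\cY\to\operatorname{Spec}R$ through smooth points of the special fibre, one on $I$ and one on $I'$. Let $H$ be $s$ times their sum, and put
\[\cA=\tfrac12\big(\pr_1^*H+\pr_2^*H-S-S'\big).\]
On $S$ we have $S|_S\equiv-M$ and $S'|_S=\cE$, while $\pr_1^*H+\pr_2^*H$ restricts to the class $\Sigma_1+\Sigma_2=M+\cE$. Hence $\cA|_S\equiv M$. On $V$, the divisor $S+S'$ restricts to $I\times\Sigma+\Sigma\times I'$, so $\cA|_V\equiv0$. The same holds on $V'$. By Lemma~\ref{heckeclosure}, the divisor
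\begin{equation}\label{relative}
W\cA-\sum c_n\cT_n
\end{equation}
is therefore nef on $S$, $V$ and $V'$.

To treat $S'$, consider the automorphism $(y_1,y_2)\mapsto(wy_2,wy_1)$. It lifts to $\cW$, exchanges $S$ and $S'$, and preserves the numerical class of $\cA$ on the special fibre. It also preserves $\cT_n$. Indeed, on $X$ we have $w(E,P)=(E/\langle P\rangle,Q)$, where the Weil pairing of $P$ and $Q$ is $\zeta$. If $\phi(P_1)=P_2$, then the dual of $\phi$ induces an isogeny $E_2/\langle P_2\rangle\to E_1/\langle P_1\rangle$ of degree $n$ sending $Q_2$ to $Q_1$.

So \eqref{relative} is nef on the whole special fibre. A curve in the geometric generic fibre specializes to an effective cycle with the same intersection numbers. Hence \eqref{relative} is nef on $Y\times Y$. There $\cA$ has degree $s$ on the fibres of both projections, so by \eqref{count} it is numerically the pullback of $\frac{p-1}{24}F$. Nefness descends along the finite surjection $Y\times Y\to X\times X$.
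\end{proof}

To check condition (1), we use the following observation.

\begin{lem}\label{transverse}
Let $\mathcal{O}$ be the local ring of $S$ at a generic point of $Z_n$, with uniformizer $t$ and residue field $\kappa$. There is an identification $\mathcal{O}/t^2=\kappa[t]/t^2$ under which $A_1,B_1\in\kappa$, while $A_2,B_2$ do not both lie in $\kappa$.
\end{lem}

\begin{proof}
Let $K_1,K_2\subset\mathcal{O}$ be the function fields of the two factors. By Lemma~\ref{heckeclosure}, $\kappa/K_1$ is finite separable. So $\mathcal{O}/t^2$ has a coefficient field $\kappa$ containing $K_1$. Suppose that it contains $A_2$ and $B_2$. Then it contains $j(E_2)$, and hence the finite separable extension $K_2$ of $\overline{\F}_p(j(E_2))$. This is impossible, because $\mathcal{O}$ is a localization of the ring generated by $K_1$ and $K_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Take $Z=Z_1$, $\cF=\{A_1-A_2,\ B_1-B_2\}$ and $W=6$ in Proposition~\ref{criterion}. The common zero set of $\cF$ in $U\times U$ is $Z_1$. By Lemma~\ref{transverse}, one of the two functions vanishes to order exactly one along each component. This gives (1), and (2) is clear. Hence $\frac{p-1}4F-\Delta$ is nef. Equality for $p\equiv1\bmod4$ is shown in Example~\ref{exsharp}.
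\end{proof}

\begin{proof}[Proof of Corollary~\ref{corheight}]
The function $\langle x,y\rangle$ is a height attached to a line bundle $\cP\equiv F-\Delta$. The restriction of $\cP$ to the diagonal has degree $2g$ and height $|x|^2$. Since $6g/(p-7)=(p-5)/4$, we have
\[\Big(\frac{3}{p-7}+\varepsilon\Big)2gF+\cP\equiv\Big(\frac{p-1}{4}F-\Delta\Big)+2g\varepsilon F.\]
This class is ample by Theorem~\ref{thmA}, so the associated height is bounded below. If $p\equiv1\bmod 4$, a constant smaller than $3/(p-7)$ gives a class of negative degree on the curve of Example~\ref{exsharp}. The height is then unbounded below.
\end{proof}

\section{Detecting Isogenies}\label{isogenies}

Fix $m\geq1$ with $8m+1<p$. We construct polynomials that vanish to order $m+1-n$ along $Z_n$. In this section, $O(x^k)$ denotes a Laurent series in $1/x$ with no term of degree above $k$.

\subsection{A Formal Solution} Put $f_i=x^3+A_ix+B_i$. The $x$-coordinate $\xi$ of a normalized isogeny satisfies
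\begin{equation}\label{ode}
f_1(x)\,\xi'(x)^2=f_2(\xi(x)).
\end{equation}
Substitute $\xi=x+\sum_{i\geq0}r_ix^{-i}$ and compare coefficients of $x^{2-i}$. This expresses $(2i+3)r_i$ as an integral polynomial in $A_1,B_1,A_2,B_2$ and $r_0,\dots,r_{i-1}$. For instance, $r_0=0$ and $5r_1=A_1-A_2$.

Since $2i+3<p$ for $i\leq4m-1$, there is a unique Laurent polynomial
\[r=x+\sum_{i=1}^{4m-1}r_ix^{-i}\quad\text{with}\quad f_1r'^2-f_2(r)=O(x^{2-4m}).\]
Each $r_i\in\F_p[A_1,B_1,A_2,B_2]$ is homogeneous of weight $2i+2$.

\subsection{Hankel Matrices} Consider the $3m\times m$ matrix
\[\mathsf{H}=(r_{i+l}),\qquad1\leq i\leq3m,\quad0\leq l\leq m-1.\]
We identify column vectors with polynomials $\delta=\sum_l\delta_lx^l$ of degree less than $m$. Write $\nu$ for the polynomial part of $\delta r$. Then $\mathsf{H}\delta=0$ means that $\delta r-\nu=O(x^{-3m-1})$.

\begin{lem}\label{exact}
Specialize $A_i,B_i$ to elements of any $\F_p$-algebra. If $\mathsf{H}\delta=0$, then
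\[f_1\,(\nu'\delta-\nu\delta')^2=\delta\,(\nu^3+A_2\nu\delta^2+B_2\delta^3).\]
\end{lem}

\begin{proof}
If we replace $\nu$ by $\delta r$, the difference of the two sides becomes $\delta^4(f_1r'^2-f_2(r))=O(x^{-2})$. We have $\nu=O(x^m)$, $\delta=O(x^{m-1})$ and $\delta r-\nu=O(x^{-3m-1})$. So the replacement changes each side by $O(x^{-2})$. The original difference is thus a polynomial that is $O(x^{-2})$, and it vanishes.
\end{proof}

\begin{lem}\label{corank}
Let $E_i\colon y^2=f_i$ be elliptic curves over a field of characteristic $p$. There is at most one normalized isogeny $E_1\to E_2$ of degree at most $m$. If there is none, then $\ker\mathsf{H}=0$. If there is one, of degree $n$, then $\dim\ker\mathsf{H}=m+1-n$.
\end{lem}

\begin{proof}
A normalized isogeny of degree $n$ is separable and has the form $(\xi(x),y\xi'(x))$. The function $\xi$ has degree $n$ and a simple pole at infinity, so its denominator has degree $n-1$. Equation \eqref{ode} forces its leading coefficient to be $1$, and then $\xi=r+O(x^{-4m})$.

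The difference of two such functions of degree at most $m$ is $O(x^{-4m})$, and its denominator has degree at most $2m-2$. So it is zero, which proves uniqueness. Moreover, every multiple of the denominator of $\xi$ of degree less than $m$ lies in $\ker\mathsf{H}$.

Conversely, let $\delta\neq0$ lie in $\ker\mathsf{H}$. By Lemma~\ref{exact}, the function $\xi=\nu/\delta=x+O(x^{-1})$ satisfies \eqref{ode}. Hence $(\xi,y\xi')$ is a normalized isogeny of degree at most $m$, and $\delta$ is a multiple of the denominator of $\xi$.
\end{proof}

\subsection{Multiplicities} The next lemma says that the kernel does not survive a first-order deformation of the second curve.

\begin{lem}\label{firstorder}
Let $E_1\colon y^2=f_1$ and $E\colon y^2=f$ be elliptic curves over a field $\kappa$ of characteristic $p$. Over $\kappa[t]/t^2$, put $f_2=f+t(\alpha x+\beta)$ with $\alpha,\beta\in\kappa$. If $\mathsf{H}\delta=0$ for some $\delta\not\equiv0\bmod t$, then $\alpha=\beta=0$.
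\end{lem}

\begin{proof}
Write $\nu/\delta=\xi_0+t\xi_1$ with $\xi_0,\xi_1\in\kappa(x)$. By Lemma~\ref{exact}, this function satisfies \eqref{ode}. In particular, with $v=y\xi_0'$, the map $\phi=(\xi_0,v)$ is a normalized isogeny $E_1\to E$ of some degree $n\leq m$.

Let $\partial=2y\,d/dx$. Then $\partial v=f'(\xi_0)$, and the coefficient of $t$ in \eqref{ode} reads
\[v\,\partial\xi_1-\xi_1\,\partial v=\alpha\xi_0+\beta.\]
Equivalently,
\[d(\xi_1/v)=\phi^*\eta,\qquad\text{where}\quad\eta=(\alpha x+\beta)\frac{dx}{2y^3}.\]

The function $\xi_1$ is a quotient of polynomials of degree at most $2m-1$, and $v=\phi^*y$ has simple zeros. So the poles of the odd function $\xi_1/v$ on $E_1$ have order at most $4m-1<p$. Take the trace along the \'etale map $\phi$ and divide by $n$. We get $\eta=dh$, where $h$ is odd and has poles of order less than $p$.

Differentiation raises the order of every such pole by exactly one. The form $\eta$ has at most double poles at $y=0$ and is regular elsewhere. Therefore $h=(bx+c)/y$ for some constants $b,c$, and
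\[\alpha x+\beta=2bf-(bx+c)f'=-bx^3-3cx^2+O(x).\]
This forces $b=c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\cF$ be the set of $m\times m$ minors of $\mathsf{H}$. They are homogeneous of weight at most $m(6m+2)+m(m-1)\leq8m^2$. We check the conditions of Proposition~\ref{criterion} with $c_n=m+1-n$ and $W=8m^2$.

Let $C$ be an irreducible curve meeting $U\times U$. If $C$ lies on none of $Z_1,\dots,Z_m$, then some minor is nonzero on $C$ by Lemma~\ref{corank}. Otherwise, that lemma shows that $C$ lies on exactly one $Z_n$. Put $\mathsf{H}$ in Smith normal form over the local ring at $C$. Exactly $m+1-n$ diagonal entries are divisible by the uniformizer $t$. By Lemmas~\ref{transverse} and~\ref{firstorder}, none is divisible by $t^2$. So the minors generate the ideal $(t^{m+1-n})$, which proves (1).

There are finitely many isogenies of degree at most $m$ between two given elliptic curves. After a general rescaling of the second equation, none of them is normalized. So (2) also follows from Lemma~\ref{corank}.
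\end{proof}

\section{The Winding Quotient}\label{winding}

We construct an effective class on $X\times X$ that acts on each newform by its central $L$-value. We then estimate this class using Theorem~\ref{thmB}. By decreasing the constant $c$ in Theorem~\ref{thmC}, we may assume that $p$ is large.

\subsection{The Winding Divisor} Let $f=\sum a_nq^n$ be a newform with character $\chi$, and put $\bar f=\sum\overline{a_n}q^n$. There is a constant $\lambda_f$ with $f(-1/pz)=\lambda_f\,pz^2\bar f(z)$. By \cite[Theorem~2.1]{AL78},
\[a_p\lambda_f=\sum_{k=1}^{p-1}\chi(k)e^{2\pi ik/p}.\]
The character $\chi$ is even. We have $|a_p|^2=p$ if $\chi\neq1$, and $a_p=\pm1$ if $\chi=1$. In both cases it follows that
\[-\lambda_f=\frac{\overline{a_p}}{p}\sum_{k=1}^{p-1}\Big(1-\cos\frac{2\pi k}{p}\Big)\chi(k).\]

Put $y_0=20(\log p)/p$ and $\psi(x)=e^{-2\pi xy_0}/x$. Splitting the integral $L(f,1)=2\pi\int_0^\infty f(iy)\,dy$ at $y_0$ gives
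\[L(f,1)=\sum_{n\geq1}\psi(n)a_n-\lambda_f\sum_{n\geq1}\frac{\overline{a_n}}{n}e^{-2\pi n/(py_0)}.\]
We define
\[\cL=\sum_{n\geq1}\psi(n)T_n+\frac1p\sum_{n\geq1}\frac{e^{-2\pi n/(py_0)}}{n}\sum_{k=1}^{p-1}\Big(1-\cos\frac{2\pi k}{p}\Big)\,{}^tT_{pn,k}.\]
The divisors are effective, their degrees grow polynomially in $n$, and the coefficients decay exponentially. So the series converges in the real N\'eron--Severi space. All coefficients are nonnegative. Since $a_pa_n=a_{pn}$, formula \eqref{eigen} gives
\begin{equation}\label{Laction}
\cL^*f=L(f,1)\,f.
\end{equation}

\subsection{Error Bounds} We now separate a multiple of the diagonal from $\cL$.

\begin{prop}\label{split}
We can write $\cL=b_1\Delta+\cR$, where $b_1\to1/3$ as $p\to\infty$, and where $(c_1p\log p)F-\cR$ is nef for an absolute constant $c_1$.
\end{prop}

\begin{proof}
Put $b_m=\psi(m)-2\psi(m+1)+\psi(m+2)$ and $H_m=\sum_{n\leq m}(m+1-n)T_n$. Summing by parts twice gives
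\[\sum_{n\geq1}\psi(n)T_n=\sum_{m\geq1}b_mH_m.\]
We have $H_1=\Delta$, and $b_1\to1/3$ because $y_0\to0$. The function $\psi''$ is positive and decreasing, so
\[0\leq b_m\leq\psi''(m)\ll m^{-3}e^{-\pi my_0}.\]

Let $C$ be an irreducible curve. We bound the contributions to $(C\cdot\cR)/(C\cdot F)$ from above.
\begin{itemize}
\item For $2\leq m\leq p/9$, Theorem~\ref{thmB} gives at most $\sum b_mm^2p\ll p\log p$.
\item For $m>p/9$, we have $e^{-\pi my_0}\leq p^{-6}$. Lemma~\ref{crude} gives at most
\[\sum_{m>p/9}b_mp^2m^4\ll p^2\sum_{m>p/9}me^{-\pi my_0}\ll1.\]
\item In the second series defining $\cL$, each component occurs in the inner sum with coefficient at most $4$. Lemma~\ref{crude} is unchanged by transposition, and $\sum_{n\leq x}\sigma(n)/n\leq2x$. So this series gives at most
\[4p\sum_{n\geq1}\frac{\sigma(n)}{n}e^{-2\pi n/(py_0)}\ll p^2y_0\ll p\log p.\qedhere\]
\end{itemize}
\end{proof}

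\subsection{Contracted Curves} We can now compare the two sides of the Lefschetz formula.

\begin{proof}[Proof of Theorem~\ref{thmC}]
Suppose that the proper morphism $\alpha_d$ is not finite. Then it contracts a curve. Lifting this curve to $X^d$, we obtain a smooth projective curve $B$ and maps $x_1,\dots,x_d\colon B\to X$, not all constant, with
\[\sum_ix_i^*f=0\qquad\text{for every newform } f\text{ with }L(f,1)\neq0.\]
Put $e=\sum_i\deg x_i>0$, and consider the symmetric effective divisor
\[\Gamma=\sum_{i,j}(x_i,x_j)_*B.\]
It satisfies $\Gamma\cdot F=2de$ and $\Gamma^*=(\sum_ix_{i*})(\sum_jx_j^*)$.

By \eqref{Laction}, $\Gamma^*\cL^*$ vanishes on holomorphic differentials. It is a real operator, so it vanishes on all of $H^1(X,\C)$. Formula \eqref{lefschetz} then gives $\Gamma\cdot\cL\geq0$.

The terms of $\Gamma$ with $i=j$ add up to $e\Delta$, and $\Delta^2=2-2g$. Applying Theorem~\ref{thmA} to the other terms gives
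\[\Gamma\cdot\Delta\leq(2-2g)e+\tfrac12(p-1)de.\]
Together with Proposition~\ref{split}, this yields
\[0\leq\Gamma\cdot\cL\leq e\Big(b_1(2-2g)+\tfrac12b_1(p-1)d+2c_1dp\log p\Big).\]
Since $g\gg p^2$, we conclude that $d\gg p/\log p$. This proves the first claim.

The Vologodsky integrals of holomorphic forms are the abelian integrals; see \cite[Section~3]{Kay22}. So the integrals from $dc_0$ to $D$ of the differentials of $J_e$ are the coordinates of the logarithm of $\alpha_d(D)\in J_e(\Q_\ell)$. The kernel of this logarithm is the torsion subgroup. It is finite and contains $J_e(\Q)$. The remaining claims follow.
\end{proof}

\section{The Algorithm}\label{algorithm}

The following procedure is meant to establish effectivity. We make no claim about its efficiency.

\begin{alg}\label{thealg}
\emph{Input:} a prime $p$ and an integer $1\leq d\leq cp/\log p$. \emph{Output:} the set $X^{(d)}(\Q)$.
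\begin{enumerate}
\item Using modular symbols, find an integral Hecke operator $\theta$ whose eigenvalue on a newform $f$ is nonzero exactly when $L(f,1)\neq0$.
\item Compute $n_0=\#J(\F_3)$.
\item Using Riemann--Roch spaces and elimination, compute the closed set
\[\{D\in X^{(d)}\mid n_0\,\theta(D-dc_0)\text{ is principal}\}.\]
\item Return the rational points of this set.
\end{enumerate}
\end{alg}

The operator $\theta$ exists because nonvanishing of $L(f,1)$ depends only on the Galois orbit of $f$. The map $J\to\theta J$ factors through an isogeny from $J_e$. So the set in Step~(3) is finite by Theorem~\ref{thmC}. If $D$ is rational, then $\theta(D-dc_0)$ is a rational torsion point of $J$ by Kato's theorem. Rational torsion injects into $J(\F_3)$, so $D$ belongs to this set.

\begin{proof}[Proof of Corollary~\ref{coralg}]
Choose $C$ so that $p>Cd\log2d$ implies $p\geq5$ and $d\leq cp/\log p$. Merel's theorem \cite{Mer96} bounds $p$ effectively in terms of $d$. A point of degree at most $d$ gives an element of $X^{(d)}(\Q)$, namely the sum of its conjugates and a multiple of $c_0$. It therefore suffices to run Algorithm~\ref{thealg} for finitely many primes.
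\end{proof}

\section{Examples}\label{examples}

\begin{eg}\label{exsharp}
Let $p\equiv1\bmod4$, and choose $k\in\F_p$ with $k^2=-1$. On $E=\C/\Z[i]$ there are $2(p-1)$ points $P$ of order $p$ with $kP=\pm iP$. The four automorphisms of $E$ act freely on them. They therefore give $(p-1)/2$ points of $X$, all fixed by the nontrivial automorphism $\langle k\rangle\colon(E,P)\mapsto(E,kP)$.

The graph $C$ of $\langle k\rangle$ has $C\cdot F=2$ and $C\cdot\Delta\geq(p-1)/2$. Hence $\tau(X)\geq(p-1)/4$. This completes the proof of Theorem~\ref{thmA}, and it gives equality in Corollary~\ref{corsurf}.
\end{eg}

\begin{eg}
Small primes provide a check on the constant. For $p=5$ we have $X\cong\PP^1$ and $F-\Delta\equiv0$. For $p=13$ the genus is $2$, and the hyperelliptic involution has $6=(p-1)/2$ fixed points. For $p=17$ the genus is $5$, and $\langle4\rangle$ is a bielliptic involution with $8=(p-1)/2$ fixed points.

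For $p\geq19$ we have $2g-2>(p-1)/2$. Theorem~\ref{thmA} then shows that $X$ is neither hyperelliptic nor bielliptic, in agreement with \cite{JK04}.
\end{eg}

\begin{eg}\label{excontract}
The map $\rho\colon X\to X_0(p)$ has degree $(p-1)/2$. As $y$ runs over $X_0(p)$, the divisors $\rho^*(y+wy)$ trace out a curve in $X^{(p-1)}$. A newform with nontrivial character has trace zero on $X_0(p)$. A newform with trivial character and $L(f,1)\neq0$ satisfies $w^*f=-f$. So every differential of $J_e$ vanishes on this curve, and $\alpha_{p-1}$ contracts it.
\end{eg}

\end{document}
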